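\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}

\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\lk}{lk}
\def\R{\mathbb{R}}
\def\tH{\widetilde H}

\begin{document}
\title[Maximal graded Betti numbers]{Maximal graded Betti numbers of flag and irreducible simplicial polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The special graded Betti numbers $b_k(P)$ of a simplicial polytope $P$ form the linear strand of the minimal free resolution of its face ring. For every dimension and every number of vertices, we find the maximum of each $b_k(P)$ among flag polytopes and among irreducible polytopes. In each class one polytope attains all the maxima, and, apart from extreme values of $k$, any one of them characterizes it. This solves a problem of Choi and Kim in dimension $3$, together with its extension to all dimensions. The result for flag polytopes holds for all flag homology spheres.
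\end{abstract}

\maketitle

\section{Introduction}

The cohomology ring of a quasitoric manifold is a quotient of the face ring of a simplicial polytope $P$ \cite{DJ}. Choi, Panov and Suh \cite{CPS} proved that this quotient still determines the graded Betti numbers $\beta_{i,j}(P)$ of the face ring. It is therefore natural to ask which values these numbers take, and when they determine $P$. Choi and Kim \cite{CK} call $P$ \emph{combinatorially rigid} if no other simplicial polytope has the same graded Betti numbers.

We identify a simplicial polytope with its boundary complex, and write $P=Q$ for combinatorial equivalence. By Hochster's formula, the \emph{special graded Betti numbers} $b_k(P)=\beta_{k-1,k}(P)$, $k\ge1$, are
\begin{equation}\label{eq:bk}
b_k(P)=\sum_{W\subset V(P),\ |W|=k}\bigl(\cc(P|_W)-1\bigr),
\end{equation}
where $\cc(P|_W)$ is the number of components of the subcomplex induced on $W$. In dimension $3$ they determine all graded Betti numbers.

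A simplicial $d$-polytope is \emph{irreducible} if it is not a connected sum, or equivalently if it has no minimal non-face with $d$ vertices. It is \emph{flag} if all its minimal non-faces have two vertices. For $d=3$ the two classes differ only by the tetrahedron, but for $d\ge4$ the second is much smaller.

The rigidity theorems of \cite{CK} rest on an extremal result: among irreducible $3$-polytopes with $n$ vertices, the bipyramid is the only one that maximizes $b_{n-4}$. Choi and Kim asked for the maximum of every $b_k$ \cite[Problem~1]{CK}, and for a generalization of their work to arbitrary dimension \cite[Problem~3]{CK}. In this paper we find all these maxima in all dimensions, for both classes.

Let $C_m$ be the cycle of length $m$. Then
\[
b_k(C_m)=\frac{m(k-1)}{m-k}\binom{m-2}{k}\quad(2\le k\le m-2),\qquad b_k(C_m)=0\quad(k\ge m-1).
\]
Consider the following simplicial $d$-polytopes with $n$ vertices, where $*$ is the join:
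\[
A_{d,n}=C_{n-d+1}*\partial\Delta^{d-2},\qquad
B_{d,n}=C_{n-2d+4}*\underbrace{S^0*\cdots*S^0}_{d-2}.
\]
They are dual to the products of a polygon with a simplex and with a cube. For $d=3$ both are the bipyramid. Our main result is the following.

\begin{thm}\label{thm:flag}
Let $d\ge3$, and let $K$ be a flag simplicial $d$-polytope, or more generally a flag homology $(d-1)$-sphere, with $n$ vertices. Put $m=n-2d+4$. Then for every $k\ge2$,
\[
b_k(K)\le b_k(B_{d,n})=b_k(C_m)+(d-2)\delta_{k,2}.
\]
If equality holds for one $k$ with $4\le k\le m-2$, then $K=B_{d,n}$.
\end{thm}

The range of $k$ in the last sentence cannot be enlarged. Both sides vanish for $k\ge m-1$, and all iterated suspensions of flag $2$-spheres give equality for $k=2,3$.

\begin{thm}\label{thm:irr}
Let $d\ge3$, and let $P$ be an irreducible simplicial $d$-polytope with $n\ge d+2$ vertices. Then for every $k\ge2$,
\[
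b_k(P)\le b_k(A_{d,n})=b_k(C_{n-d+1})+\delta_{d,3}\,\delta_{k,2}.
\]
Suppose that equality holds for one $k\le n-d-1$, where $k\ge4$ if $d=3$. Then $P=A_{d,n}$.
\end{thm}

Flagness and irreducibility can be read off from the numbers $\beta_{1,j}$. So these theorems give a strong form of combinatorial rigidity: within its class, the extremal polytope is determined by $d$, $n$ and a single Betti number. For $d=3$, Poincar\'e duality shows that the bipyramid maximizes every graded Betti number among irreducible polytopes.

So far, sharp bounds were known for the class of all simplicial polytopes. There $b_k\le(k-1)\binom{n-d}{k}$, with equality for stacked polytopes; see Terai and Hibi \cite{TH}, Migliore and Nagel \cite{MN} and Murai \cite{Murai}. Juhnke-Kubitzke and Venturello \cite{JV} gave bounds for balanced complexes.

For flag spheres, three special cases of Theorem~\ref{thm:flag} have been studied. The vanishing of $b_k$ for $k\ge m-1$ is the connectivity theorem of Athanasiadis \cite{Ath}. The case $d=3$, $k=n-4$ is the result of Choi and Kim mentioned above. The case $k=2$ is the inequality $\gamma_2\ge0$, conjectured by Gal \cite{Gal} and studied by Nevo \cite{Nevo}. For $d\le5$ this inequality follows from the theorem of Davis and Okun \cite{DO}, and Novik and Zheng \cite{NZ} give weaker bounds for larger $d$. We do not use these results. For $k\ge4$ the number $b_k$ is not a function of the face numbers, and our concern is the whole strand.

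We prove Theorem~\ref{thm:flag} by comparing a sphere with the suspension of a vertex link. Chudnovsky and Nevo \cite{CN} proposed such a comparison for $\gamma$-vectors. We pass from one to the other by contracting edges. The effect of a contraction on $b_k$ is analogous to that of an inner projection in the work of Han and Kwak \cite{HK}, and the role of common neighbors is as in Whiteley's vertex splitting \cite{Wh}. The difficulty is that a flag sphere may have no edge whose contraction is flag (see \cite{LN,CN}). We therefore contract whole vertex sets, in an order dictated by the original sphere and its links. Theorem~\ref{thm:irr} for $d\ge4$ has a shorter proof, which combines the method of \cite{Murai} with results on global rigidity.

The paper is arranged as follows. In Section~\ref{sec:contr} we study contractions of graphs. In Section~\ref{sec:flag} we prove the inequality in Theorem~\ref{thm:flag}, and in Section~\ref{sec:rigid} we treat the case of equality and give applications. In Section~\ref{sec:irr} we prove Theorem~\ref{thm:irr}.

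\section{Contractions and special graded Betti numbers}\label{sec:contr}

Graphs are finite and simple, and $|\Gamma|$ is the number of vertices of $\Gamma$. For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ that have a neighbor in $X$, and let $N[X]=X\cup N(X)$. The graph $\Gamma/X$ is obtained by identifying $X$ to one vertex and discarding loops and repeated edges. A \emph{missing edge} is a pair of distinct non-adjacent vertices. Put
\[
b(\Gamma)=\sum_{W\subset V(\Gamma)}\bigl(\cc(\Gamma|_W)-1\bigr)q^{|W|},
\]
where $\cc(\emptyset)=0$. All inequalities between polynomials in $q$ are coefficientwise.

The components of a proper subset of $C_m$ are counted by their last vertices. Hence
\[
b(C_m)=mq(1+q)^{m-2}-(1+q)^m+q^m,
\]
which gives the formula for $b_k(C_m)$ in the introduction. Suspension adds $q^2$ to $b$, so $b(B_{d,n})=b(C_{n-2d+4})+(d-2)q^2$.

Fix an integer $e\ge2$. All graphs in this section, including the quotients, are assumed to have at least $2e$ vertices. Define
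\[
\lambda(\Gamma)=\lambda_e(\Gamma)=b(B_{e,|\Gamma|})-b(\Gamma).
\]
For $|\Gamma|\ge|\Gamma'|$ we write
\[
\Gamma\succeq\Gamma'\qquad\text{if}\qquad \lambda(\Gamma)\ge(1+q)^{|\Gamma|-|\Gamma'|}\lambda(\Gamma').
\]
This relation is transitive, and it holds when $\Gamma'$ is obtained from $\Gamma$ by deleting edges.

\begin{defn}
An edge $uv$ is \emph{good} if there are
\begin{enumerate}
\item a set $S$ of $2e-4$ common neighbors of $u$ and $v$ which is the union of $e-2$ disjoint missing edges, and
\item a path from $u$ to $v$ of length at least two which avoids $S$.
\end{enumerate}
We call this path a \emph{detour}.
\end{defn}

\begin{lem}\label{lem:contr}
Let $uv$ be a good edge of $\Gamma$ whose detour has $\ell$ interior vertices, and put $m=|\Gamma|-2e+4$. Then
\[
\lambda(\Gamma)\ge(1+q)\lambda(\Gamma/uv)+\bigl(q^{\ell+1}(1+q)^{m-2-\ell}-q^{m-1}\bigr).
\]
In particular $\Gamma\succeq\Gamma/uv$. If $\ell\le m-3$, the last term has positive coefficients in degrees $\ell+1,\dots,m-2$.
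\end{lem}

\begin{proof}
For $W\subset V(\Gamma)-\{u,v\}$, let $\alpha$, $\beta$ and $s=s(W)$ be the numbers of components of $\Gamma|_W$ that are adjacent to $u$, to $v$, and to both. Adding $u$ or $v$ to $W$ changes the number of components by $1-\alpha$ or $1-\beta$, respectively. Adding both changes it by $1-\alpha-\beta+s$, and so does adding the contracted vertex in $\Gamma/uv$. It follows that
\[
b(\Gamma)-(1+q)\,b(\Gamma/uv)=q\sum_W\bigl(1-s(W)\bigr)q^{|W|}.
\]
If $W$ meets $S$, then $s(W)\ge1$, and $s(W)=2$ if $W$ is one of the $e-2$ missing edges. There are $m-2$ vertices outside $S\cup\{u,v\}$. If $W$ consists of such vertices and contains the interior of the detour, then $s(W)\ge1$. Hence the right-hand side is at most
\[
q(1+q)^{m-2}-q^{\ell+1}(1+q)^{m-2-\ell}-(e-2)q^3.
\]
On the other hand,
\[
b(B_{e,|\Gamma|})-(1+q)\,b(B_{e,|\Gamma|-1})=q(1+q)^{m-2}-q^{m-1}-(e-2)q^3.
\]
Subtracting gives the lemma.
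\end{proof}

To prove $\Gamma\succeq\Gamma/O$ for a vertex set $O$, we will sometimes have to contract a vertex of $O$ into a vertex \emph{outside} $O$. The next lemma allows this.

\begin{lem}\label{lem:absorb}
Let $O=O'\sqcup\{o\}$ be a vertex set of $\Gamma$, and let $t\notin O$. Suppose that $ot$ is a good edge, with set $S$ and detour $o,s,\dots,t$, and that $S\cup\{s,t\}\subset N[O']$. If $\Gamma/ot\succeq(\Gamma/ot)/O'$, then $\Gamma\succeq\Gamma/O$.
\end{lem}

\begin{proof}
Let $H$ be the set of neighbors of $o$ outside $N[O']$. Form $\Gamma^\sharp$ by replacing the edge $oh$ with the edge $th$ for each $h\in H$. Then $ot$ is still good in $\Gamma^\sharp$, and $\Gamma^\sharp/ot=\Gamma/ot$. Moreover $\Gamma^\sharp/O$ is obtained from $(\Gamma/ot)/O'$ by deleting some edges at $t$. Thus
\[
\Gamma^\sharp\succeq\Gamma/ot\succeq(\Gamma/ot)/O'\succeq\Gamma^\sharp/O.
\]
It remains to show that
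\begin{equation}\label{eq:slide}
b(\Gamma)-(1+q)^{|O'|}\,b(\Gamma/O)\le b(\Gamma^\sharp)-(1+q)^{|O'|}\,b(\Gamma^\sharp/O).
\end{equation}

Let $w$ be the image of $O$ in the quotients. Note that $\Gamma^\sharp/O$ arises from $\Gamma/O$ by replacing $wh$ with $th$ for $h\in H$. For $W\subset V(\Gamma)$, let $\overline W$ be $W-O$, together with $w$ if $o\in W$. The left-hand side of \eqref{eq:slide} is $\sum_W D(W)q^{|W|}$, where
\[
D(W)=\cc(\Gamma|_W)-\cc\bigl((\Gamma/O)|_{\overline W}\bigr).
\]
Define $D^\sharp(W)$ in the same way from $\Gamma^\sharp$. We show that $D(W)\le D^\sharp(W)$.

If $W$ contains both or neither of $o$ and $t$, the replacements change no component, and $D(W)=D^\sharp(W)$.

Assume $o\in W$ and $t\notin W$. We pass from $\Gamma^\sharp$ to $\Gamma$ by adding, one at a time, the edges $oh$ on $W$ and the edges $wh$ on $\overline W$. The graph on $W$ maps to the graph on $\overline W$. So whenever $wh$ joins two components, so does $oh$. Hence $D(W)\le D^\sharp(W)$.

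Assume $t\in W$ and $o\notin W$. We pass from $\Gamma$ to $\Gamma^\sharp$ by adding the edges $th$ on both $W$ and $\overline W$. The graph on $\overline W=W-O$ is a subgraph of the graph on $W$. So whenever $th$ joins two components on $W$, it does so on $\overline W$. Again $D(W)\le D^\sharp(W)$.
\end{proof}

\section{The maximum of $b_k(P)$ for flag polytopes}\label{sec:flag}

Homology is taken over a fixed field. A \emph{homology $(d-1)$-sphere} is a simplicial complex in which the link of each face $\sigma$, including $\sigma=\emptyset$, has the homology of a sphere of dimension $d-1-|\sigma|$. If $K$ is such a complex with vertex set $V$, then Alexander duality gives
\begin{equation}\label{eq:alex}
\tH^i(K|_{V-X})\cong\tH_{d-2-i}(K|_X)\qquad(X\subset V).
\end{equation}
If $K$ is flag, its links are induced subcomplexes and are flag homology spheres. We use the same letter for a flag complex and its graph.

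The first lemma is a standard argument; compare Meshulam \cite{Mes}.

\begin{lem}\label{lem:pairs}
If $K$ is a flag complex and $\tH_{j-1}(K|_X)\ne0$, then $X$ contains $j$ disjoint missing edges.
\end{lem}

\begin{proof}
Induct on $j$, the case $j=0$ being trivial. Take $X$ minimal and let $x\in X$. The Mayer--Vietoris sequence gives $\tH_{j-2}(K|_{X\cap N(x)})\ne0$. Since $K|_X$ is not a cone, $x$ lies in a missing edge of $X$. Add it to $j-1$ disjoint missing edges in $X\cap N(x)$.
\end{proof}

\begin{lem}\label{lem:dual}
Let $K$ be a flag homology $(d-1)$-sphere with vertex set $V$.
\begin{enumerate}
\item[(a)] If $K|_{V-X}$ is disconnected, then $\tH_{d-2}(K|_X)\ne0$. In particular $|X|\ge2d-2$.
\item[(b)] If $X\ne V$, then $\tH_{d-1}(K|_X)=0$.
\item[(c)] For a vertex $v$, the set $V-N[v]$ is nonempty and connected. Every neighbor of $v$ has a neighbor in it.
\end{enumerate}
\end{lem}

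\begin{proof}
Parts (a) and (b) follow from \eqref{eq:alex} and Lemma~\ref{lem:pairs}. The first assertion of (c) follows from \eqref{eq:alex}, since $K|_{N[v]}$ is a cone. For the second, apply the first to $v$ in the link of the given neighbor.
\end{proof}

Our induction passes to links, but the numbers $b_k$ are computed in the whole graph. The following notion records what the whole graph contributes. Recall that $e\ge2$ is fixed.

\begin{defn}
Let $K$ be a flag homology $(d-1)$-sphere with vertex set $V$, where $1\le d\le e$. Let $O\subset V$ be a nonempty connected set with $N[O]\ne V$. A \emph{host} of $(K,O)$ is a graph $\Gamma$ with a map $\pi\colon V\to V(\Gamma)$ such that the following hold.
\begin{enumerate}
\item[(H1)] Adjacent vertices of $K$ have equal or adjacent images.
\item[(H2)] Each $u\in N[O]$ is the only preimage of $\pi(u)$, and two vertices of $N[O]$ are adjacent in $K$ if and only if their images are adjacent. We identify $N[O]$ with its image.
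\item[(H3)] For each face $\sigma$ of $K$ that meets $O$, there are $e-d$ disjoint missing edges of $\Gamma$ whose vertices lie outside $\pi(V)$ and are adjacent to all vertices of $\sigma$. We call them the \emph{outer pairs} of $\sigma$.
\end{enumerate}
\end{defn}

Here $N[O]$ is taken in $K$. By Lemma~\ref{lem:dual}(a) we have $|N(O)|\ge2d-2$, so $\Gamma/O$ has at least $(2d-2)+2+2(e-d)=2e$ vertices. The next proposition is the key step.

\begin{prop}\label{prop:key}
If $\Gamma$ is a host of $(K,O)$, then $\Gamma\succeq\Gamma/O$.
\end{prop}

\begin{proof}
We use induction on $d$ and, for fixed $d$, on $|O|$. There is nothing to prove if $|O|=1$, and this covers $d=1$. Let $d\ge2$. Neighborhoods are taken in $K$ unless we say otherwise.

Put $T=N(O)$. Since $K$ is connected, it has an edge $xc$ with $x\in T$ and $c\notin N[O]$. Put $Z=O\cap N(x)$. Let $Z_1,Z_2,\dots$ be the components of $Z$, and let $O_1,O_2,\dots$ be the components of $O-Z$. Then $x\notin N[O_i]$. Let $U_i$ be the component of $V-N[O_i]$ that contains $x$, and put $\Sigma_i=N(U_i)$. The set $\Sigma_i$ separates $U_i$ from $O_i$, and
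\begin{equation}\label{eq:sigma}
N(O_i)\cap Z\ \subset\ \Sigma_i\ \subset\ N(O_i)\ \subset\ Z\cup T.
\end{equation}

Suppose that there is an edge between $O_i$ and $Z_j$. Let $T_{ij}$ be the set of vertices of $T$ that form a triangle with such an edge. We call the pair $(i,j)$ \emph{closed} if $\Sigma_i\subset Z_j\cup T_{ij}$, and \emph{open} otherwise. By \eqref{eq:sigma}, if $O_i$ is adjacent to two components of $Z$, then all its pairs are open. Since $O$ is connected, we can choose for each $i$ a component $Z_{j(i)}$ adjacent to $O_i$. We call $i$ open or closed according to the pair $(i,j(i))$.

\smallskip
\noindent\textbf{Claim.} \emph{If $(i,j)$ is open, then $T_{ij}$ contains $d-2$ disjoint missing edges.}
\smallskip

Define a $1$-cochain on $K|_{V-T_{ij}}$ with value $1$ on each edge directed from $Z_j$ to $O_i$, and value $0$ on the edges that do not join these two sets. In this complex, the third vertex of a triangle on such an edge lies in $O$, and hence in $Z_j\cup O_i$. So the cochain is a cocycle. Choose $s\in\Sigma_i-(Z_j\cup T_{ij})$. Take a closed walk that goes from $x$ to $Z_j$, then to $O_i$, through $O_i$ to $s$, and through $U_i$ back to $x$. It avoids $T_{ij}$, and the cocycle has value $1$ on it. Thus $\tH^1(K|_{V-T_{ij}})\ne0$. The claim follows from \eqref{eq:alex} and Lemma~\ref{lem:pairs}.

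We now contract $O$ in four steps. All contractions take place inside $N[O]$. So they do not affect the outer pairs, and by (H1) a walk in $K$ always has as its image a walk in the current graph, possibly with repeated vertices.

\smallskip
\noindent\textbf{Step 1.} \emph{Contract each $O_i$ to a vertex $o_i$.}

The sets $O_i$ are pairwise non-adjacent. So after some of them have been contracted, the current graph is still a host of $(K,O_i)$ for each remaining $i$. Since $|O_i|<|O|$, the induction hypothesis gives $\Gamma\succeq\Gamma_1$, where $\Gamma_1$ is the resulting graph.

\smallskip
\noindent\textbf{Step 2.} \emph{For each $j$ in turn, contract}
\[
Z_j^+=Z_j\cup\{o_i: i\in I_j\},\qquad\text{where } I_j=\{i: i\text{ is closed and }j(i)=j\}.
\]

Fix $j$, and let $\Gamma'$ be obtained from $\Gamma_1$ by contracting the earlier sets $Z_{j'}^+$. We must show that $\Gamma'\succeq\Gamma'/Z_j^+$.

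Let $i\in I_j$. By Lemma~\ref{lem:dual}(a) we have $\tH_{d-2}(K|_{\Sigma_i})\ne0$. Since $c\in N(x)-\Sigma_i$, Lemma~\ref{lem:dual}(b) applied to $\lk x$ shows that $\Sigma_i\not\subset N(x)$. Fix a linear order on $V$, and let $t_i$ be the smallest element of $\Sigma_i-N(x)$. Since $i$ is closed and $Z_j\subset N(x)$, we have $t_i\in T_{ij}$.

Starting from $\Gamma'$, contract the edges $o_it_i$, $i\in I_j$, in weakly increasing order of $t_i$, and keep the name $t_i$ for the contracted vertex. Call the result $\Gamma''$. The choice of the order ensures that
\begin{equation}\label{eq:order}
t_{i'}\notin\Sigma_i-\{t_i\}\quad\text{if $o_{i'}t_{i'}$ is contracted before $o_it_i$.}
\end{equation}
Indeed, $t_{i'}\le t_i$ and $t_{i'}\notin N(x)$.

We check that Lemma~\ref{lem:absorb} applies to each contraction $o_it_i$, for the set consisting of $Z_j$ and those $o_{i'}$, $i'\in I_j$, that are still present. The vertex $t_i$ has neighbors in both $O_i$ and $U_i$, so $\Sigma_i\cap N(t_i)$ separates $\lk t_i$. By Lemmas~\ref{lem:dual}(a) and \ref{lem:pairs}, it contains $d-2$ disjoint missing edges. By \eqref{eq:order} they are still missing in the current graph. Since $t_i\in T_{ij}$, there is a triangle $\sigma$ of $K$ with vertices in $O_i$, $Z_j$ and $\{t_i\}$. Let $S$ be the union of these $d-2$ missing edges and the outer pairs of $\sigma$. All vertices of $S$ are common neighbors of $o_i$ and $t_i$.

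Since $K|_{\Sigma_i}$ is not a cone, there is a vertex $s\in\Sigma_i-N[t_i]$. Take a walk in $K$ from $s$ through $U_i$ to $t_i$. Its image avoids $o_i$, and it avoids $S$ by (H2) and \eqref{eq:order}. This gives a detour $o_i,s,\dots,t_i$. Finally, each vertex of $S\cup\{s,t_i\}$ lies in $Z_j$ or has a neighbor in $Z_j$, because $\Sigma_i\subset Z_j\cup T_{ij}$ and $\sigma$ meets $Z_j$.

By repeated use of Lemma~\ref{lem:absorb}, it now suffices to prove that $\Gamma''\succeq\Gamma''/Z_j$. The set $Z_j$ is connected in $\lk x$, and the vertex $c$ of $\lk x$ lies outside $N[Z_j]$. By the induction on $d$, it is enough to show that $\Gamma''$, with the natural map, is a host of $(\lk x,Z_j)$.

Condition (H1) is clear. The closed neighborhood of $Z_j$ in $\lk x$ lies in $Z_j\cup(T\cap N(x))$. None of these vertices has been involved in a contraction, so (H2) holds.

For (H3), let $\sigma$ be a face of $\lk x$ that meets $Z_j$. We need one missing edge in addition to the outer pairs that $\sigma$ has as a face of $K$. The link of $\sigma$ in $K$ contains $x$ and is not a cone, so it contains a vertex $y\notin N[x]$. Then $y\in T$, or $y\in O_i$ for some $i$. The image $\bar y$ of $y$ in $\Gamma''$ is $y$, $o_i$ or $t_i$. In each case all preimages of $\bar y$ in $V$ lie in $N[O]-N[x]$. Hence $\{x,\bar y\}$ is a missing edge of $\Gamma''$ that avoids the image of $\lk x$, and both its vertices are adjacent to all of $\sigma$. This completes Step~2.

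Note that $\Gamma''$ was only auxiliary. We continue with $\Gamma'/Z_j^+$, in which the graph induced on $T$ is the original one.

\smallskip
\noindent\textbf{Step 3.} \emph{For each open $i$ in turn, contract the edge from $o_i$ to the image $w$ of $Z_{j(i)}$.}

Put $j=j(i)$. Let $S$ consist of the $d-2$ missing edges in $T_{ij}$ given by the Claim, and the outer pairs of an edge between $O_i$ and $Z_j$. Choose $s\in\Sigma_i-(Z_j\cup T_{ij})$. By \eqref{eq:sigma}, $s$ lies in $T$ or in another component of $Z$, so its image is neither $o_i$ nor $w$. Take a walk in $K$ from $s$ through $U_i$ to $x$, and then to $Z_j$. Its image avoids $S$ and $o_i$, and so gives a detour. Thus $o_iw$ is good, and Lemma~\ref{lem:contr} applies.

\smallskip
\noindent\textbf{Step 4.} \emph{Contract the remaining edges in the image of $O$, one at a time.}

Now every vertex in the image of $O$ is adjacent to $x$, and each $O_i$ has the same image as $Z_{j(i)}$. So an edge in the image of $O$ comes from an edge of $K$ between some $O_i$ and some $Z_j$ with $j\ne j(i)$. The pair $(i,j)$ is then open. Choose $S$ as in Step~3, and take the path through $x$ as the detour. The edge is good, and Lemma~\ref{lem:contr} applies.

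Since $O$ is connected, we end with $\Gamma/O$. By transitivity, $\Gamma\succeq\Gamma/O$.
\end{proof}

We obtain the inequality in Theorem~\ref{thm:flag} in the following stronger form.

\begin{thm}\label{thm:link}
Let $K$ be a flag homology $(d-1)$-sphere with $d\ge3$. Let $v$ be a vertex, and put $a=|V-N[v]|$. Then
\[
\lambda_d(K)\ge(1+q)^{a-1}\lambda_{d-1}(\lk v)\ge0.
\]
\end{thm}

\begin{proof}
Take $e=d$ and $O=V-N[v]$. By Lemma~\ref{lem:dual}(c), $K$ is a host of $(K,O)$, and $K/O$ is the graph of $S^0*\lk v$. Since suspension adds $q^2$ to $b$, we have $\lambda_d(S^0*\lk v)=\lambda_{d-1}(\lk v)$. So the first inequality is Proposition~\ref{prop:key}. The second follows by induction on $d$, since $\lambda_2$ vanishes on cycles.
\end{proof}

\section{Rigidity of the extremal flag polytopes}\label{sec:rigid}

Call a flag sphere \emph{standard} if it is some $B_{d,n}$, and \emph{octahedral} if it is $B_{d,2d}$. In a standard sphere which is not octahedral, the factor $C_m$ is the only induced cycle of length at least $5$.

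\begin{lem}\label{lem:links}
Let $K$ be a flag homology $(d-1)$-sphere with $d\ge4$, all of whose vertex links are standard. Then $K$ is standard, or $d=4$ and $K=C_a*C_b$ with $a,b\ge5$.
\end{lem}

\begin{proof}
We first show that a flag homology sphere of dimension at least $2$ is octahedral if all its vertex links are. Fix a vertex $v$. Each $u\in N(v)$ has exactly one neighbor $v_u$ outside $N[v]$, and $v_u$ is adjacent to all of $\lk uv$. So $v_u=v_{u'}$ whenever $u,u'\in N(v)$ are adjacent. Since $\lk v$ is connected, a single vertex $v^*\notin N[v]$ is adjacent to all of $N(v)$. Comparing degrees gives $N(v^*)=N(v)$. By Lemma~\ref{lem:dual}(c), the sphere is the suspension of $\lk v$.

We may therefore assume that some vertex link of $K$ contains an induced cycle $Y$ of length at least $5$. Let $X\ne\emptyset$ be the set of vertices adjacent to all of $Y$. For $v\in X$, the cycle $Y$ is the polygon factor of $\lk v$, so $N(v)\subset X\cup Y$. By Lemma~\ref{lem:dual}(a), the cycle $Y$ does not separate $K$. Hence $K=Y*K|_X$. The complex $K|_X$ is the link of an edge of $Y$, so it is a flag homology $(d-3)$-sphere, and its vertex links are octahedral. If $d\ge5$, it is octahedral by the first paragraph. If $d=4$, it is a cycle.
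\end{proof}

The next theorem completes the proof of Theorem~\ref{thm:flag}.

\begin{thm}\label{thm:strict}
Let $K$ be a flag homology $(d-1)$-sphere with $n$ vertices, where $d\ge3$, and put $m=n-2d+4$. If $K$ is not standard, then $m\ge6$ and $\lambda_d(K)$ has positive coefficients in degrees $4,\dots,m-2$.
\end{thm}

\begin{proof}
We take $e=d$, and use induction on $d$ and $n$.

Assume $d=3$. The graph of $K$ is $4$-connected. It is not $4$-regular, since otherwise Euler's formula would make $K$ the octahedron. By Martinov's theorem \cite{Mar}, a $4$-connected graph which is not $4$-regular has an edge $uv$ whose contraction is $4$-connected. Then $K'=K/uv$ is a flag $2$-sphere.

The link of $uv$ is a missing edge $S=\{y,y'\}$. By Lemma~\ref{lem:dual}(c), there are vertices $r\in N(u)-N[v]$ and $r'\in N(v)-N[u]$. A path from $r$ to $v$ avoiding $\{u,y,y'\}$ shows that $uv$ is good. If $K'$ is not standard, we are done by Lemma~\ref{lem:contr} and induction.

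Suppose that $K'$ is a bipyramid, and let $w$ be the contracted vertex. The vertices $y,y'$ are not a suspension pair of $K'$, since otherwise $K$ would be a bipyramid too. So $K'$ is not the octahedron, $m\ge6$, and $y,y'$ lie on the polygon of $K'$. If $w$ is an apex, then $r,r'$ lie on the polygon, and we let $p$ be the other apex. If $w$ lies on the polygon, then $r,r'$ are the apexes, and we let $p$ be a vertex of the polygon other than $w,y,y'$. In both cases $u,r,p,r',v$ is a detour with $\ell=3\le m-3$. Now apply Lemma~\ref{lem:contr} and the inequality $\lambda_3(K')\ge0$.

Assume $d\ge4$, and suppose that some $\lk v$ is not standard. Its parameter is $m'=m-a+1$, with $a$ as in Theorem~\ref{thm:link}. By induction, $m'\ge6$ and $\lambda_{d-1}(\lk v)$ has positive coefficients in degrees $4,\dots,m'-2$. The assertion then follows from Theorem~\ref{thm:link}.

By Lemma~\ref{lem:links}, the only remaining case is $K=C_a*C_b$ with $a,b\ge5$. Here $m=a+b-4\ge6$. An edge of $C_a$ is good with $\ell=1$: take $S\subset C_b$, and a detour through a fifth vertex of $C_b$. Its contraction is the flag sphere $C_{a-1}*C_b$, so Lemma~\ref{lem:contr} applies again.
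\end{proof}

We record three consequences. Recall that the $\gamma$-numbers are defined from the $h$-polynomial by $h(t)=\sum_i\gamma_it^i(1+t)^{d-2i}$.

\begin{cor}
Let $K$, $d$ and $m$ be as in Theorem~\ref{thm:flag}.
\begin{enumerate}
\item[(a)] We have $\gamma_2\ge0$ and $\gamma_3\le(\gamma_1+4)\gamma_2$.
\item[(b)] If $m\ge5$, then at most $m(m-3)/2$ sets of $2d-2$ vertices separate $K$, with equality only for $K=B_{d,n}$.
\item[(c)] The first Betti number of the real moment-angle manifold of $K$ is at most $(m-4)2^{m-2}+d$, with equality only for $K=B_{d,n}$.
\end{enumerate}
\end{cor}

\begin{proof}
For a flag complex, $b_2=\binom n2-f_1$ and $b_3=2\binom n3-(n-2)f_1+f_2$. Since $\gamma_i(B_{d,n})=0$ for $i\ge2$, the numbers $f_1$ and $f_2$ of $K$ exceed those of $B_{d,n}$ by $\gamma_2$ and $\gamma_3+(2d-6)\gamma_2$. As $\gamma_1=n-2d$, part (a) is the case $k=2,3$ of Theorem~\ref{thm:flag}. The number in (b) is at most $b_{m-2}(K)$, and the number in (c) is $\sum_{k\ge2}b_k(K)$; see \cite[Chapter~4]{BP}. Both parts now follow from Theorems~\ref{thm:flag} and \ref{thm:strict}.
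\end{proof}

\section{The maximum of $b_k(P)$ for irreducible polytopes}\label{sec:irr}

We now prove Theorem~\ref{thm:irr}. For $d=3$ the polytope is flag, and Theorem~\ref{thm:flag} applies. Let $d\ge4$. Since the graph of $\partial\Delta^{d-2}$ is complete, we have $b_k(A_{d,n})=b_k(C_{n-d+1})$.

Let $P$ have $n\ge d+2$ vertices, and place them at generic points of $\R^d$. Let $\Theta\subset\R^n$ be spanned by the all-ones vector and the $d$ coordinate vectors of this placement. A \emph{stress matrix} is a symmetric $n\times n$ matrix which vanishes at the missing edges of $P$ and whose kernel contains $\Theta$. Put $r=n-d-1$. We use the following results.
\begin{enumerate}
\item[(R1)] The graph of $P$ is generically rigid in $\R^d$, so the stress matrices form a space of dimension $g_2=f_1-dn+\binom{d+1}2$ (see Kalai \cite{Kalai}).
\item[(R2)] For $d\ge4$, the graph of a connected triangulated $(d-1)$-manifold is generically globally rigid in $\R^d$ if it is $(d+1)$-connected (Cruickshank, Jackson and Tanigawa \cite{CJT}).
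\item[(R3)] A generic placement of a generically globally rigid graph with $n\ge d+2$ vertices has a stress matrix of rank $r$ (Gortler, Healy and Thurston \cite{GHT}).
\item[(R4)] If $d\ge4$, $n\ge d+3$, $P$ is irreducible and $g_2=1$, then $P=A_{d,n}$ (Nevo and Novinsky \cite{NN}).
\end{enumerate}

Let $E$ be a vector space and let $Q\subset\operatorname{Sym}^2E$ be a subspace. For $k\ge2$, let $L_k(Q)$ be the kernel of the Koszul differential
\[
\partial\colon\textstyle\bigwedge^{k-2}E\otimes Q\longrightarrow\bigwedge^{k-3}E\otimes\operatorname{Sym}^3E.
\]
If a homogeneous ideal has no linear forms and has quadratic part $Q$, then $\dim L_k(Q)$ is the Betti number $\beta_{k-1,k}$ of its quotient ring.

\begin{lem}\label{lem:koszul}
Let $\overline E$ be a quotient of $E$, and suppose that $Q$ maps injectively to $\operatorname{Sym}^2\overline E$, with image $\overline Q$. Then $L_k(Q)\to L_k(\overline Q)$ is injective.
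\end{lem}

\begin{proof}
By induction we may assume that $\overline E=E/\langle\theta\rangle$. Choose a complement $E'$ of $\theta$. Write an element of $L_k(Q)$ as $\sigma_0+\theta\wedge\sigma_1$, with $\sigma_0,\sigma_1\in\bigwedge E'\otimes Q$. If its image is zero, then $\sigma_0=0$. The component of $\partial(\theta\wedge\sigma_1)=0$ in $\bigwedge E'\otimes\operatorname{Sym}^3E$ is $\sigma_1$ multiplied by $\theta$ in the second factor. Hence $\sigma_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr} for $d\ge4$]
If a set $X$ separates the graph of $P$, then $\tH_{d-2}(P|_X)\ne0$ by \eqref{eq:alex}. So $|X|\ge d$, with equality only if $X$ is a minimal non-face. Since $P$ is irreducible, its graph is $(d+1)$-connected. By (R2) and (R3) there is a stress matrix $\Omega$ of rank $r$.

Let $E=\R^n$ have basis $x_1,\dots,x_n$, and put $\overline E=E/\Theta$, so that $\dim\overline E=r$. Let $Q$ be spanned by the monomials $x_ux_v$ of the missing edges. Then $b_k(P)=\dim L_k(Q)$. The stress matrices are exactly the linear functionals on $\operatorname{Sym}^2\overline E$ that vanish on the image $\overline Q$ of $Q$. By (R1),
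\[
\dim\overline Q=\binom{r+1}2-g_2=\binom n2-f_1=\dim Q.
\]
Moreover $\Omega$ is a nondegenerate form on $\overline E$, and $\overline Q$ lies in the hyperplane $\Omega^\perp\subset\operatorname{Sym}^2\overline E$. Lemma~\ref{lem:koszul} gives
\begin{equation}\label{eq:chain}
b_k(P)\le\dim L_k(\overline Q)\le\dim L_k(\Omega^\perp).
\end{equation}

Extend scalars to $\mathbb C$, where all nondegenerate forms are equivalent. An Artinian reduction of the face ring of $C_{r+2}$ is Gorenstein with Hilbert function $(1,r,1)$. Its quadratic relations therefore form the hyperplane of a nondegenerate form. Artinian reduction preserves graded Betti numbers, so $\dim L_k(\Omega^\perp)=b_k(C_{r+2})$. As $r+2=n-d+1$, this proves the inequality.

Suppose that equality holds for some $k$ with $2\le k\le r$. Then \eqref{eq:chain} gives $L_k(\overline Q)=L_k(\Omega^\perp)\ne0$. Let $Q_0$ be the smallest subspace with $L_k(\Omega^\perp)\subset\bigwedge^{k-2}\overline E\otimes Q_0$. It is nonzero, contained in $\overline Q$, and invariant under the orthogonal group of $\Omega$. This group acts irreducibly on the space $\Omega^\perp$ of traceless symmetric tensors. Hence $\overline Q=\Omega^\perp$, that is, $g_2=1$. By (R4), $P=A_{d,n}$.
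\end{proof}

\section{Further study}

Our results do not address the classification of reducible combinatorially rigid $3$-polytopes \cite[Problem~2]{CK}. They also suggest the following problems.

Theorems~\ref{thm:flag} and \ref{thm:irr} treat the two ends of a family of classes considered by Nevo \cite{Nevo}.

\begin{prob}
For $3\le j\le d-2$, find the maximum of $b_k(P)$ among simplicial $d$-polytopes with $n$ vertices whose minimal non-faces have at most $j$ vertices.
\end{prob}

The Claim in the proof of Proposition~\ref{prop:key} uses Alexander duality in the whole sphere.

\begin{prob}
Does Theorem~\ref{thm:flag} hold for all connected flag triangulations of closed manifolds?
\end{prob}

\begin{prob}
For $d\ge4$, find the maxima of the remaining graded Betti numbers of flag $d$-polytopes with $n$ vertices.
\end{prob}

\end{document}
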